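\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rmax}{\widetilde{\max}}
\newcommand{\der}{\mathrm{d}}
\newcommand{\ddc}{\mathrm{d}\mathrm{d}^c}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

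\begin{document}

\title{Large Darboux Balls in the Moduli Space of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fenchel-Nielsen coordinates are global Darboux coordinates for the Weil-Petersson form on Teichm\"uller space, but they do not descend to the moduli space $M_g$. We prove that $M_g$ nevertheless contains a symplectically embedded ball whose capacity is linear in $g$, so that its Gromov width grows polynomially. For this we show that the Seshadri constant of the class $\kappa_1$ at a general point is at least linear in $g$. It also follows that there is one integer $m$ for which the $m$-canonical map of $M_g$ is birational in every genus $g\ge 30$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{History and motivation}
Let $\mathcal{T}_g$ be the Teichm\"uller space in genus $g\ge 3$ and let $M_g$ be its quotient by the mapping class group. Put $n=3g-3$. By a theorem of Wolpert \cite{wolpert1985a}, the suitably normalized Weil-Petersson form is
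\[
\omega_{WP}=\sum_{i=1}^{n}\der\ell_i\wedge\der\tau_i
\]
in any system of Fenchel-Nielsen coordinates. Hence $\mathcal{T}_g$ is symplectomorphic to the standard $\R^{2n}$. The moduli space has finite volume, and one may ask how large a Darboux chart on it can be.

The usual measure of size goes back to Gromov \cite{gromov1985}. The \emph{capacity} of a standard ball of radius $R$ is $\pi R^2$. The \emph{Gromov width} of a symplectic manifold is the supremum of the capacities of the balls of the same dimension that embed in it symplectically. Let $M_g^\circ\subset M_g$ be the manifold of curves without nontrivial automorphisms, and let $w_g$ be the Gromov width of $(M_g^\circ,\omega_{WP})$. Thus $w_g$ measures the largest symplectic ball in $\mathcal{T}_g$ that misses all of its other translates.

The known geometry of $M_g$ suggests very different answers. By the collar lemma, the Fenchel-Nielsen coordinates descend, up to twists and a finite group, where all the pants curves are short. That region only holds balls of bounded capacity. Wu \cite{wu2019} shows that the Weil-Petersson inradius of $M_g$ has order $\sqrt{\log g}$, and a Euclidean ball with this radius has capacity of order $\log g$. On the other hand, the volume of $M_g$, whose asymptotics are studied by Mirzakhani-Zograf \cite{mz2015}, leaves room for capacity of order $g^{5/3}$. The problem is therefore to decide whether $w_g$ follows the small metric scale or grows polynomially. We know of no published lower bound that tends to infinity with $g$.

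There is a parallel problem in algebraic geometry. McDuff-Polterovich \cite{mp1994} bound the Gromov width of a polarized projective manifold from below by Demailly's Seshadri constant \cite{demailly1992}; see \cite[Section 5.1]{lazarsfeld2004}. For compact ball quotients, Hwang-To \cite{ht1999} bound Seshadri constants from below in terms of the injectivity radius. Since $M_g$ is metrically thin, we need a different source of local positivity.

\subsection{Statement of results}
Our first theorem says that the growth is polynomial.

\begin{theorem}\label{width}
There is a constant $C$ such that, for every $g\ge 3$,
\[
\frac{g}{140}\le w_g\le C g^{5/3}.
\]
\end{theorem}

The new part is the lower bound. The upper bound is the volume obstruction. We do not determine the exact exponent, which lies between $1$ and $5/3$, and we make no attempt to optimize constants.

Let $\Mb_g$ be the Deligne-Mumford compactification and $\kappa=\kappa_1$ the first Mumford class, which is ample. For $p\in M_g^\circ$, the Seshadri constant is
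\[
\epsilon(\kappa;p)=\inf_{Z\ni p}\frac{\kappa\cdot Z}{\mult_p Z},
\]
where $Z$ runs over the irreducible curves of $\Mb_g$ through $p$. We deduce Theorem \ref{width} from the following estimate.

\begin{theorem}\label{seshadri}
For every $g\ge 3$ there is a nonempty Zariski open set $U\subset M_g^\circ$ such that $\epsilon(\kappa;p)>g/2600$ for all $p\in U$.
\end{theorem}

On the universal curve this gives the exact order of growth of the Seshadri constant. See Remark \ref{universal}.

Harris-Mumford \cite{hm1982} and Eisenbud-Harris \cite{eh1987} prove that $M_g$ is of general type for $g\ge 24$. The theorem of Hacon-McKernan, Takayama and Tsuji (see \cite{hmk2006}) then makes the $m$-canonical map birational once $m$ exceeds a number depending on the dimension. Theorem \ref{seshadri} removes this dependence.

\begin{theorem}\label{pluri}
Let $g\ge 30$ and $m\ge 2\cdot 10^6$. Then the $m$-canonical map of any smooth projective model of $M_g$ is birational onto its image.
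\end{theorem}

\subsection{About the proofs}
We estimate a Seshadri constant first at a very special point $p_0$, given by the curve
\[
X_0:\quad y^2=x^{2g+2}-1.
\]
We show that a complete one-parameter family of stable curves which passes through $X_0$ with total multiplicity $\mu$ has Hodge degree at least a constant times $g\mu$ (Theorem \ref{special}).

There are two cases. If the general fiber is not hyperelliptic, we use the failure of Max Noether's theorem at $X_0$. Counting the torsion in the cokernel of Noether's multiplication map is a familiar device in the study of fibered surfaces; see for instance Konno \cite{konno1999}. If the general fiber is hyperelliptic, we attach ten invariants of bounded weight to each branch point. At $X_0$ all branch points have the same invariants. A Wronskian argument shows that in any nontrivial family the invariants vary at half of the branch points or more (Lemma \ref{frozen}). Each such branch point contributes a definite amount to the degree.

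The estimate at $p_0$ produces a Weil-Petersson plurisubharmonic function with a large logarithmic pole. We then move the pole to a nearby point without automorphisms. Although $\Aut(X_0)$ has order $8g+8$, its general orbit in the deformation space is a union of only eight linearly independent sets. For this reason the move costs a bounded factor.

Finally we replace the pole by a Fubini-Study ball. This follows the idea of McDuff-Polterovich, carried out with regularized maxima of potentials as in Witt Nystr\"om \cite{wn2018}. We arrange that the change of the symplectic form has compact support in $M_g$. Moser's argument then applies in spite of the incompleteness of the metric.

\section{The moduli space and its tautological classes}
In this section we fix notation and state the known results that we use. A general reference is \cite{acg2011}. Throughout, $g\ge 3$, $n=3g-3$ and $N=2g+2$. Divisor classes have rational coefficients.

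\subsection{Charts and families}\label{charts}
Let $p=[X]\in M_g$ and $\Gamma=\Aut(X)$. Since $g\ge3$, the group $\Gamma$ acts faithfully on the Kuranishi space of $X$. After linearizing this action we obtain a \emph{chart at $p$}. It consists of a coordinate $z$ on a neighborhood of the closed unit ball of $\C^n$, on which $\Gamma$ acts unitarily, and an identification of the quotient with a neighborhood of $p$. The stabilizer of a point $z$ is the automorphism group of the corresponding curve. Functions and forms on $M_g$ are called smooth, plurisubharmonic or positive if they are so in all charts.

By a \emph{family} we mean a family $f:S\to B$ of stable curves of genus $g$ over a smooth connected projective curve whose moduli map $B\to\Mb_g$ is not constant. Every irreducible curve in $\Mb_g$ is the image of such a map. If $b\in B$ maps to $p$, the moduli map lifts near $b$ to a holomorphic map $t\mapsto z(t)$ into the chart, unique up to $\Gamma$. Let $\ord_b$ be the order of vanishing of $z(t)$ at $b$, and put
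\[
\mu_p(f)=\sum_{b\mapsto p}\ord_b .
\]
A finite base change multiplies $\mu_p(f)$ and the degrees of all divisor classes by the same number.

\begin{definition}\label{defsesh}
For $p\in M_g$, let $\epsilon(p)$ be the infimum of $\deg_B\kappa/\mu_p(f)$ over all families with $\mu_p(f)>0$.
\end{definition}

If $p\in M_g^\circ$, then $\epsilon(p)=\epsilon(\kappa;p)$. At the other points it is an orbifold version of the Seshadri constant.

\subsection{Divisor classes}
Let $\lambda$ be the Hodge class and $\delta=\sum\delta_i$ the boundary class. Then $\lambda$ is semiample and big, and $\kappa=12\lambda-\delta$ is ample. For any family, the bundle $f_*\omega_{S/B}$ is nef \cite{fujita1978}, and Mumford's formula \cite{mumford1977} reads
\begin{equation}\label{mumford}
\deg f_*\omega_{S/B}^{\otimes 2}=\deg_B(13\lambda-\delta).
\end{equation}
If the general fiber is smooth, then $\deg_B\delta\ge0$, and the slope inequality of Cornalba-Harris \cite{ch1988} gives $\deg_B\kappa\ge(4-4/g)\deg_B\lambda$. So in that case
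\begin{equation}\label{slope}
\tfrac{8}{3}\deg_B\lambda\le\deg_B\kappa\le 12\deg_B\lambda .
\end{equation}

On $\Mb_{0,N}$, let $\psi_1,\dots,\psi_N$ be the cotangent line bundles at the marked points. For $2\le k\le N/2$, let $D_k$ be the sum of the boundary divisors that split the marked points into $k$ and $N-k$. Taking double covers defines a morphism $h:\Mb_{0,N}\to\Mb_g$ onto the closure of the hyperelliptic locus. We have
\begin{align}
\sum_{i=1}^N\psi_i&=\sum_k\frac{k(N-k)}{N-1}D_k,\label{psi}\\
h^*\lambda&=\sum_{k\text{ even}}\frac{k(N-k)}{8(N-1)}D_k+\sum_{k\text{ odd}}\frac{(k-1)(N-k-1)}{8(N-1)}D_k.\label{hlambda}
\end{align}
For (\ref{psi}) see \cite{fg2003}. Formula (\ref{hlambda}) is the pullback of the Cornalba-Harris relation \cite{ch1988}
\[
(8g+4)\lambda=g\xi_0+\sum_{i\ge1}2(i+1)(g-i)\xi_i+\sum_{j\ge1}4j(g-j)\delta_j,
\]
in which the hyperelliptic boundary classes $\xi_0$, $\xi_i$, $\delta_j$ pull back to $2D_2$, $D_{2i+2}$, $\frac12D_{2j+1}$. For odd $k$ we have $(k-1)(N-k-1)\ge\frac49k(N-k)$. Therefore, for any map from a smooth projective curve $B$ to $\Mb_{0,N}$ whose image meets $M_{0,N}$,
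\begin{equation}\label{lambdapsi}
\deg_B h^*\lambda\ge\frac1{18}\sum_{i=1}^N\deg_B\psi_i .
\end{equation}

We also use Kapranov's description of $\psi_i$ \cite{kapranov1993}. Given $(x_1,\dots,x_N)\in M_{0,N}$, choose a M\"obius transformation that sends $x_i$ to $\infty$ and the other points to numbers $u_j$, $j\ne i$, with $\sum u_j=0$. The vector $u$ is determined up to scale. The resulting map extends to a morphism
\begin{equation}\label{kapranov}
K_i:\Mb_{0,N}\to\PP\Big(\Big\{u\in\C^{N-1}\,\Big|\,\sum u_j=0\Big\}\Big),\qquad K_i^*\OO(1)=\psi_i .
\end{equation}
In particular $\psi_i$ is nef.

\subsection{The Weil-Petersson form}
Write $\ddc=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\theta=\omega_{WP}/2\pi^2$. Wolpert proves that $\theta$ extends to $\Mb_g$ as a closed positive current in the class $\kappa$ with continuous local potentials. We use this in the following equivalent form.

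\begin{theorem}[Wolpert \cite{wolpert1983,wolpert1985b}]\label{wolpert}
The $\Q$-line bundle $\kappa$ has a continuous Hermitian metric $\|\cdot\|$ over $\Mb_g$ which is smooth over $M_g$ and whose first Chern form there is $\theta$.
\end{theorem}

In a chart we write $\theta=\ddc\rho$ with $\rho$ smooth and $\Gamma$-invariant. A function $\phi$ on $M_g$ is \emph{$\theta$-psh} if $\rho+\phi$ is plurisubharmonic in every chart. We say that $\phi$ \emph{tends to $-\infty$ at infinity} if it does so along every sequence that leaves all compact subsets of $M_g$.

\section{Seshadri constants and symplectic balls}
The goal of this section is Theorem \ref{ball}, which bounds $w_g$ from below by a Seshadri constant. The preliminary results are stated at orbifold points as well, because we use them again in Section \ref{last}.

\subsection{Potentials with a logarithmic pole}
The next two propositions adapt Demailly's analytic description of Seshadri constants \cite{demailly1992} to our setting.

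\begin{proposition}\label{pole}
Let $p\in M_g$ and $0<a<\epsilon(p)$. There is a smooth function $\phi$ on $M_g\setminus\{p\}$ such that
\begin{itemize}
\item $\theta+\ddc\phi>0$,
\item $\phi=a\log|z|^2+O(1)$ in a chart at $p$, and
\item $\phi$ tends to $-\infty$ at infinity.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\nu=|\Gamma|$. Let $\mathfrak a\subset\OO_{\Mb_g}$ be the ideal sheaf, trivial away from $p$, of functions whose pullback to the chart vanishes to order at least $\nu$ at $0$. For a linear form $l$, the product $\prod_{\gamma\in\Gamma}l\circ\gamma$ is homogeneous of degree $\nu$ and lies in $\mathfrak a$. Such products have no common zero except $0$. Hence local generators $f_j$ of $\mathfrak a$ satisfy
\begin{equation}\label{size}
\log\sum|f_j|^2=\nu\log|z|^2+O(1).
\end{equation}

Let $\beta:Y\to\Mb_g$ be the blow-up of $\mathfrak a$, with $\mathfrak a\OO_Y=\OO_Y(-F)$. The moduli map of any family lifts to $Y$, and (\ref{size}) gives $\deg_BF=\nu\mu_p(f)$. So $\beta^*\kappa-(\epsilon(p)/\nu)F$ has nonnegative degree on every curve not contracted by $\beta$. Since $-F$ is $\beta$-ample, this class is nef. Also $\beta^*\kappa-tF$ is ample for small $t>0$. Fix a rational number $a'$ with $a<a'<\epsilon(p)$. Then $\beta^*\kappa-(a'/\nu)F$ is ample, and so is
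\[
A=\beta^*(\kappa-\eta\delta)-(a'/\nu)F
\]
for a small rational $\eta>0$.

Take $k$ sufficiently divisible, so that $kA$ is base point free. Regard a basis of $H^0(Y,kA)$ as a collection of sections $s_j$ of $k\beta^*\kappa$, and put
\[
\phi_0=\frac1k\log\sum\|s_j\|^2 .
\]
On $M_g\setminus\{p\}$ the $s_j$ have no common zero, so $\phi_0$ is smooth there and $\theta+\ddc\phi_0\ge0$. Near $F$ they generate the ideal of $(ka'/\nu)F$. As $F$ is compact, (\ref{size}) gives $\phi_0=a'\log|z|^2+O(1)$. They vanish on the boundary and the metric is continuous, so $\phi_0$ tends to $-\infty$ at infinity. The function $\phi=(a/a')\phi_0$ satisfies $\theta+\ddc\phi\ge(1-a/a')\theta$ and has all the required properties.
\end{proof}

\begin{proposition}\label{converse}
Let $\phi$ be a $\theta$-psh function on $M_g$ which is bounded above and locally bounded away from $p$. If $\phi\le a\log|z|^2+O(1)$ in a chart at $p$, then $\epsilon(p)\ge a$.
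\end{proposition}

\begin{proof}
Take a family with $\mu_p(f)>0$ and pull back the singular metric $\|\cdot\|^2e^{-\phi}$ to $B$. Away from the finitely many points with singular fiber, its local weights are subharmonic and not identically $-\infty$. Near those points they are bounded above by Theorem \ref{wolpert}, so they extend subharmonically. The curvature is thus a positive measure of total mass $\deg_B\kappa$. It has an atom of mass at least $a\ord_b$ at each $b$ over $p$. Hence $\deg_B\kappa\ge a\mu_p(f)$.
\end{proof}

\subsection{Changing the pole}
Let $\rmax$ be a regularized maximum. This is a smooth convex function on $\R^2$, nondecreasing in each variable, with $\rmax(x+t,y+t)=\rmax(x,y)+t$, and equal to $\max(x,y)$ when $|x-y|\ge1$. The regularized maximum of two plurisubharmonic functions is plurisubharmonic. If both are smooth and strictly plurisubharmonic, so is their regularized maximum. The same holds for $\theta$-psh functions.

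\begin{lemma}\label{graft}
Let $p$, $a$, $\phi$ be as in Proposition \ref{pole} and let $0<c<a$. Let $G$ be a $\Gamma$-invariant plurisubharmonic function on $\C^n$ with $G=c\log|z|^2+O(1)$ as $|z|\to\infty$. Then there is $r\in(0,1/4)$ such that, for every small $s>0$, there is a $\theta$-psh function $\phi_s$ on $M_g$ with the following properties.
\begin{itemize}
\item $\phi_s=\phi$ outside the image of $\{|z|\le1/2\}$.
\item $\phi_s$ is locally bounded outside the image of $\{|z|\le r\}$.
\item $\rho+\phi_s=G(z/s)+\mathrm{const}$ on $\{|z|<2r\}$.
\end{itemize}
If $G$ is smooth and strictly plurisubharmonic, then $\phi_s$ is smooth and $\theta+\ddc\phi_s>0$ on $M_g$.
\end{lemma}

\begin{proof}
Put $\Psi=\rho+\phi$. Choose $R$ and $L$ such that $|G-c\log|z|^2|\le L$ for $|z|\ge R$. Next choose $T$ such that
\[
c\log|z|^2+L-T<\Psi-1\quad\text{for }1/2\le|z|\le1 .
\]
Since $c<a$, there is $r\in(0,1/4)$ such that
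\[
c\log|z|^2-L-T>\Psi+1\quad\text{for }0<|z|\le 2r .
\]
For $s<r/R$ let $\chi_s(z)=G(z/s)+c\log s^2-T$. On $\{|z|\ge r\}$ this differs from $c\log|z|^2-T$ by at most $L$. Hence $\rmax(\chi_s,\Psi)$ equals $\chi_s$ for $r<|z|<2r$ and equals $\Psi$ for $1/2\le|z|\le1$. Define $\rho+\phi_s$ to be $\chi_s$ on $\{|z|<2r\}$ and $\rmax(\chi_s,\Psi)$ on $\{r<|z|<1\}$. These functions are $\Gamma$-invariant and agree on the overlap. Extending by $\phi$ gives $\phi_s$.
\end{proof}

\subsection{The existence of Darboux balls}

\begin{theorem}\label{ball}
For every $p\in M_g^\circ$ we have $w_g\ge2\pi^2\epsilon(\kappa;p)$.
\end{theorem}

\begin{proof}
Let $0<c<a<\epsilon(\kappa;p)$ and apply Lemma \ref{graft} with $G=c\log(1+|z|^2)$. Choose $T$ so large that $\phi_s>1-T$ on $\{|z|\le r\}$, and put
\[
u=\rmax(\phi_s,-T)+T .
\]
The function $u$ is smooth. It has compact support in $M_g$ because $\phi_s$ tends to $-\infty$ at infinity. Since $\theta$ and $\theta+\ddc\phi_s$ are positive, the forms $\theta_t=\theta+t\,\ddc u$ are K\"ahler for $0\le t\le1$.

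On $\{|z|<r\}\subset M_g^\circ$ we have $\theta_1=c\,\ddc\log(s^2+|z|^2)$. The map
\[
z\mapsto\sqrt{\frac{c}{\pi}}\,\frac{z}{\sqrt{s^2+|z|^2}}
\]
is a symplectomorphism from this set onto the standard ball of capacity $cr^2/(s^2+r^2)$.

Now lift everything to $\mathcal T_g$ and define a vector field $V_t$ by $\iota_{V_t}\theta_t=-\der^cu$. It is invariant under the mapping class group and its support has compact image in $M_g$. So its flow exists for $0\le t\le1$. By Moser's computation the time one map pulls $\theta_1$ back to $\theta$. This map commutes with the mapping class group, hence preserves stabilizers, and descends to a symplectomorphism $(M_g^\circ,\theta)\to(M_g^\circ,\theta_1)$.

Thus $w_g\ge2\pi^2cr^2/(s^2+r^2)$. As $r$ does not depend on $s$, we may let $s\to0$ and then $c\to\epsilon(\kappa;p)$.
\end{proof}

\section{Degree estimates}
Let $X_0$ be the curve $y^2=x^N-1$ and $p_0=[X_0]$. In this section we prove the following.

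\subsection{The estimate at $X_0$}

\begin{theorem}\label{special}
Every family satisfies
\[
\deg_B\lambda\ge\frac{g+1}{432}\,\mu_{p_0}(f).
\]
\end{theorem}

If $\mu_{p_0}(f)>0$, the general fiber is smooth and (\ref{slope}) applies. So we obtain:

\begin{corollary}\label{specialcor}
$\epsilon(p_0)\ge(g+1)/162$.
\end{corollary}

Since $\lambda$ is nef, we may fix a family with $\mu:=\mu_{p_0}(f)>0$. We treat separately the cases where its general fiber is not hyperelliptic and where it is.

\subsection{The non-hyperelliptic case}

\begin{proposition}\label{nonhyp}
If the general fiber is not hyperelliptic, then $\deg_B\lambda\ge(g-2)\mu/13$.
\end{proposition}

\begin{proof}
Consider the multiplication map
\[
\Sym^2f_*\omega_{S/B}\to f_*\omega_{S/B}^{\otimes2}.
\]
By Max Noether's theorem it is generically surjective, so its cokernel $\mathcal Q$ has finite length. Its image is a quotient of a nef bundle and has nonnegative degree. By (\ref{mumford}), the length of $\mathcal Q$ is at most $13\deg_B\lambda$.

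The same multiplication map is defined over the chart at $p_0$. Since $X_0$ is hyperelliptic, its rank at the origin is $2g-1$, while the target has rank $3g-3$. So near the origin the target has a surjection onto $\OO^{g-2}$ whose composition with the multiplication map vanishes at the origin. Pull this back to $B$ near a point $b$ over $p_0$, with local parameter $t$. We find that $\mathcal Q_b$ surjects onto $(\OO_{B,b}/t^{\ord_b})^{g-2}$. Hence the length of $\mathcal Q$ is at least $(g-2)\mu$.
\end{proof}

\subsection{The hyperelliptic case}
Suppose that the general fiber is hyperelliptic. After a finite base change we can label the branch points. The moduli map is then $h\circ\sigma$ for a nonconstant map $\sigma:B\to\Mb_{0,N}$.

The set $h^{-1}(p_0)\subset M_{0,N}$ consists of the orderings of the $N$th roots of unity. Near each of these points, taking double covers identifies $M_{0,N}$ with the hyperelliptic locus in the chart at $p_0$, which is a submanifold. So for $b$ over $p_0$, the number $\ord_b$ is also the order of vanishing of $\sigma$ in local coordinates centered at $\sigma(b)$.

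In the coordinates of (\ref{kapranov}), consider the power sums
\[
p_{k}^{(i)}=\sum_{j\ne i}u_j^k\in H^0(\Mb_{0,N},\psi_i^{\otimes k}).
\]
At any point of $h^{-1}(p_0)$, and for any $i$, the numbers $u_j$ are, up to order and scale,
\[
\cot(\pi/N),\ \cot(2\pi/N),\ \dots,\ \cot((N-1)\pi/N).
\]
Hence $p_2^{(i)}\ne0$ there. Moreover the value $c_k$ of $(p_k^{(i)})^2/(p_2^{(i)})^k$ depends neither on $i$ nor on the point. So the sections
\[
F_k^{(i)}=(p_k^{(i)})^2-c_k(p_2^{(i)})^k\in H^0(\Mb_{0,N},\psi_i^{\otimes2k})
\]
vanish on the whole of $h^{-1}(p_0)$.

\begin{definition}
An index $i$ is \emph{frozen} if $\sigma^*F_k^{(i)}$ is identically zero for every $k=3,\dots,12$.
\end{definition}

\begin{lemma}\label{frozen}
Fewer than $N/2$ indices are frozen.
\end{lemma}

\begin{proof}
Since $\mu>0$, we can choose a point of $B$ which maps into $M_{0,N}$, at which $\der\sigma\ne0$, and at which no $p_2^{(i)}$ vanishes. Let $t$ be a parameter centered there and represent $\sigma$ by distinct holomorphic functions $x_1(t),\dots,x_N(t)$. Write $x_j$ and $\dot x_j$ for their values and derivatives at $t=0$. The condition $\der\sigma\ne0$ means that
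\begin{equation}\label{nontrivial}
(\dot x_j+v(x_j))_{j=1}^N\ne0\quad\text{for every polynomial $v$ of degree at most $2$}.
\end{equation}
Let $P=\prod_j(x-x_j)$ and $P_j=P/(x-x_j)$. The polynomials $P,P_1,\dots,P_N$ are linearly independent. By (\ref{nontrivial}), the space
\[
W=\Big\langle P,\ \sum_jP_j,\ \sum_jx_jP_j,\ \sum_jx_j^2P_j,\ \sum_j\dot x_jP_j\Big\rangle
\]
has dimension $5$.

We claim that if $i$ is frozen, then some nonzero element of $W$ vanishes to order at least $14$ at $x_i$. Choose M\"obius transformations $A_t$, holomorphic in $t$, such that $A_t(x_i(t))=\infty$ and such that the numbers $u_j(t)=A_t(x_j(t))$, $j\ne i$, satisfy $\sum u_j=0$ and $\sum u_j^2=1$. Because $i$ is frozen, $(\sum u_j^k)^2=c_k$ for $3\le k\le12$. So the first twelve power sums of the $u_j(t)$ are constant.

Put $y_j(t)=A_0^{-1}A_t(x_j(t))$. Then $y_j(0)=x_j$ and $y_i(t)=x_i$. Also $\dot y_j=\dot x_j+v(x_j)$ for one polynomial $v$ of degree at most $2$. Both $A_0$ and $x\mapsto1/(x-x_i)$ send $x_i$ to $\infty$, so they differ by an affine map. Hence the numbers $1/(y_j(t)-x_i)$, $j\ne i$, also have constant first twelve power sums. By Newton's identities their first twelve elementary symmetric functions are constant. Therefore the polynomial
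\[
R_t(x)=(x-x_i)\prod_{j\ne i}\Big(1-\frac{x-x_i}{y_j(t)-x_i}\Big)
\]
is independent of $t$ modulo $(x-x_i)^{14}$. On the other hand $R_t=e(t)\prod_j(x-y_j(t))$ with $e(0)\ne0$. Its derivative at $t=0$ is
\[
\dot e(0)P-e(0)\sum_j(\dot x_j+v(x_j))P_j .
\]
This lies in $W$ and is nonzero by (\ref{nontrivial}). The claim follows.

Let $i$ be frozen and let $a_0<\dots<a_4$ be the orders of vanishing at $x_i$ of the nonzero elements of $W$. Then $a_4\ge14$, so the Wronskian of $W$ vanishes at $x_i$ to order $\sum_l(a_l-l)\ge10$. This Wronskian is a nonzero polynomial. Using a basis of $W$ with distinct degrees, all at most $N$, we see that its degree is at most $5(N-4)$. So at most $(N-4)/2$ indices are frozen.
\end{proof}

\begin{proposition}\label{hyp}
If the general fiber is hyperelliptic, then $\deg_B\lambda\ge N\mu/864$.
\end{proposition}

\begin{proof}
If $i$ is not frozen, then $\sigma^*F_k^{(i)}$ is a nonzero section of $\sigma^*\psi_i^{\otimes2k}$ for some $k\le12$. It vanishes to order at least $\ord_b$ at each $b$ over $p_0$. Hence $\deg_B\psi_i\ge\mu/24$. If $i$ is frozen, we still have $\deg_B\psi_i\ge0$. Lemma \ref{frozen} and (\ref{lambdapsi}) give
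\[
\deg_B\lambda\ge\frac1{18}\cdot\frac N2\cdot\frac\mu{24}=\frac{N\mu}{864}.\qedhere
\]
\end{proof}

We have $N/864=(g+1)/432$, and this is at most $(g-2)/13$ for $g\ge3$. So Propositions \ref{nonhyp} and \ref{hyp} prove Theorem \ref{special}.

\section{Large Darboux balls in $M_g$}\label{last}
In this section we transfer Corollary \ref{specialcor} to a general point and prove the three theorems of the introduction.

\subsection{Orbits of the automorphism group of $X_0$}
Let $\Gamma=\Aut(X_0)$ act on $\C^n$ as in a chart at $p_0$. Its quotient by the hyperelliptic involution is the group of M\"obius transformations preserving the $N$th roots of unity. This finite group contains a rotation of order $N\ge8$, so it preserves $\{0,\infty\}$ and is dihedral of order $2N$. Thus $|\Gamma|=4N$.

\begin{lemma}\label{orbit}
There is a vector $v\in\C^n$ with trivial stabilizer whose orbit $\Gamma v$ is a disjoint union of eight linearly independent sets.
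\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $N$th root of unity and $\tau(x,y)=(\zeta x,y)$. The automorphism $\tau$ has order $N$. It multiplies the holomorphic quadratic differential $x^j\der x^2/y^2$ by $\zeta^{j+2}$ for $0\le j\le N-4$. Since $\C^n$ is dual to $H^0(X_0,\omega^{\otimes2})$, the action of $\tau$ on it has at least $N-3\ge N/2$ distinct eigenvalues.

The action of $\Gamma$ is faithful. So a general $v$ has trivial stabilizer and has a nonzero component in every eigenspace of $\tau$. By the Vandermonde determinant,
\[
S=\{v,\tau v,\dots,\tau^{N/2-1}v\}
\]
is linearly independent. The required sets are $\gamma S$ and $\gamma\tau^{N/2}S$, where $\gamma$ runs over representatives of the four left cosets of $\langle\tau\rangle$.
\end{proof}

\begin{lemma}\label{green}
There is a $\Gamma$-invariant plurisubharmonic function $H$ on $\C^n$, smooth outside $\Gamma v$, such that $H=\log|z-v|^2+O(1)$ near $v$ and $H=16\log|z|^2+O(1)$ as $|z|\to\infty$.
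\end{lemma}

\begin{proof}
Let $S_1,\dots,S_8$ be the sets of Lemma \ref{orbit}. In suitable homogeneous coordinates, $S_\alpha\subset\C^n\subset\PP^n$ is a set of coordinate points. So its ideal sheaf in $\PP^n$ is generated by quadrics. Let $Q_{\alpha,j}$ be these quadrics, viewed as polynomials on $\C^n$, and put
\[
H_\alpha=\log\sum_j|Q_{\alpha,j}|^2 .
\]
This function is plurisubharmonic and smooth outside $S_\alpha$. It is $\log|z-v'|^2+O(1)$ near each $v'\in S_\alpha$. It is $2\log|z|^2+O(1)$ at infinity, because the quadrics have no common zero on the hyperplane at infinity. Take for $H$ the average of $H_1+\dots+H_8$ over $\Gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{seshadri}}
Put $c=g/162$ and choose $a$ with $c<a<(g+1)/162$. By Corollary \ref{specialcor}, we may apply Proposition \ref{pole} at $p_0$. Then we apply Lemma \ref{graft} with $G=(c/16)H$, taking $s$ so small that $|sv|<r$.

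Let $p\in M_g^\circ$ be the image of $sv$. The $\theta$-psh function $\phi_s$ is locally bounded away from $p$. It is bounded above, since it is upper semicontinuous and tends to $-\infty$ at infinity. In the coordinate $z-sv$ at $p$, it equals $(c/16)\log|z-sv|^2+O(1)$. Proposition \ref{converse} gives
\[
\epsilon(\kappa;p)\ge\frac{c}{16}=\frac g{2592}>\frac g{2600}.
\]

For $q\in M_g^\circ$, the inequality $\epsilon(\kappa;q)>g/2600$ holds exactly when $\kappa-(g/2600)E_q$ is ample on the blow-up of $\Mb_g$ at $q$, where $E_q$ is the exceptional divisor. These blow-ups form a projective family over $M_g^\circ$, and ampleness is a Zariski open condition \cite[Theorem 1.2.17]{lazarsfeld2004}. So the set $U$ of such points $q$ is open, and it contains $p$. \qed

\begin{remark}\label{universal}
Let $\pi:\Mb_{g,1}\to\Mb_g$ be the forgetful map. The class $\kappa_1$ on $\Mb_{g,1}$ is $\pi^*\kappa+\psi_1$, and $\psi_1$ is nef. Let $x\in\pi^{-1}(U)$. The fiber through $x$ is smooth and has degree $2g-2$. Any other irreducible curve $Z$ through $x$ satisfies
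\[
\kappa_1\cdot Z\ge\kappa\cdot\pi_*Z\ge\frac{g}{2600}\mult_{\pi(x)}\pi_*Z\ge\frac{g}{2600}\mult_xZ .
\]
Hence $g/2600\le\epsilon(\kappa_1;x)\le2g-2$.
\end{remark}

\subsection{Proof of Theorem \ref{width}}
Theorems \ref{seshadri} and \ref{ball} give
\[
w_g\ge\frac{2\pi^2g}{2600}\ge\frac g{140}.
\]
For the upper bound, a ball of capacity $w$ in $\R^{2n}$ has volume $w^n/n!$. By \cite{mz2015}, the Weil-Petersson volume of $M_g$ is at most $C_1^g(2g)!$ for an absolute constant $C_1$. Hence
\[
w_g\le\big(C_1^g\,(2g)!\,(3g-3)!\big)^{1/(3g-3)}\le Cg^{5/3}.
\]
This completes the proof. \qed

\subsection{Proof of Theorem \ref{pluri}}
Let $\beta:Y\to\Mb_g$ be a projective resolution which is an isomorphism over $M_g^\circ$, and put $L=\beta^*\lambda$. We use the following results of Harris-Mumford \cite{hm1982} and Eisenbud-Harris \cite{eh1987}.
\begin{itemize}
\item For $g\ge4$, the canonical class of the smooth locus of $\Mb_g$ is $13\lambda-2\delta-\delta_1$. Pluricanonical forms on that locus extend to $Y$.
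\item For $g\ge30$, there is an effective $\Q$-divisor of class $s_g\lambda-\delta_0-\sum_{i\ge1}b_i\delta_i$ with all $b_i\ge3/2$, where
\[
s_g=6+\frac{12}{g+1}\quad(g\text{ odd}),\qquad s_g=6+\frac{14g+4}{g(g+2)}\quad(g\text{ even}).
\]
It is a multiple of a Brill-Noether divisor or of a Petri divisor, respectively.
\end{itemize}
For $g\ge30$ we have $13-2s_g>1/10$. So for sufficiently divisible $k$, the bundle $k(K-\lambda/10)$ has a nonzero section on the smooth locus. Its product with any section of $k\lambda/10$ extends to a section of $kK_Y$. Since $k\lambda/10$ is base point free, we obtain
\[
K_Y\sim_\Q\tfrac1{10}L+\Delta
\]
with $\Delta$ an effective $\Q$-divisor.

Put $e=g/31200$. Let $x\ne y$ be points of $\beta^{-1}(U)$ outside the support of $\Delta$. By Theorem \ref{seshadri} and the second inequality in (\ref{slope}), the Seshadri constant of the nef and big class $L$ is at least $e$ at both points. Let $q:\widetilde Y\to Y$ be their blow-up and $E=E_x+E_y$ the exceptional divisor. The classes $q^*L-eE_x$ and $q^*L-eE_y$ are nef, and so is their average $q^*L-\frac e2E$. For $m\ge2\cdot10^6$ we have $(m-1)e/10>2n$. Hence
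\[
(m-1)q^*K_Y-nE-(m-1)q^*\Delta\ \sim_\Q\ \frac{m-1}{10}q^*L-nE
\]
is nef and big.

Let $\mathcal J$ be the multiplier ideal of $(m-1)q^*\Delta$. It is trivial near $E$. Since $K_{\widetilde Y}=q^*K_Y+(n-1)E$, Nadel's vanishing theorem \cite[Theorem 9.4.8]{lazarsfeld2004} gives
\[
H^1\big(\widetilde Y,\OO(mq^*K_Y-E)\otimes\mathcal J\big)=0 .
\]
Therefore sections of $mK_Y$ take arbitrary values at $x$ and $y$. The $m$-canonical map is thus defined and injective on a dense open set, so it is birational onto its image. \qed

\end{document}
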